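\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\SO}{\mathscr{O}}
\newcommand{\SH}{\mathscr{H}}
\newcommand{\SL}{\mathscr{L}}
\newcommand{\SP}{\mathscr{P}}
\newcommand{\SR}{\mathscr{R}}
\newcommand{\SX}{\mathscr{X}}
\newcommand{\SY}{\mathscr{Y}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OX}{\overline{X}}
\newcommand{\OH}{\overline{H}}
\newcommand{\OK}{\overline{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Kum}{\mathrm{Kum}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
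\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ch}{ch}

\title[Embeddings of general hyperk\"ahler manifolds]{Smoothings of symmetric products and embeddings of general hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,H)$ be a polarized hyperk\"ahler manifold of dimension $2n\geq 4$, of $K3^{[n]}$ type or of generalized Kummer type, with $H$ of divisibility $1$ and square $2d$. For general $(X,H)$ we determine all the very ample powers of $H$: the bundle $H^m$, $m\geq 1$, is very ample except when $X$ is of $K3^{[n]}$ type, $d=1$ and $m\leq 2$. Thus the answer does not depend on the dimension. In the exceptional case $|H|$ factors through the quotient of $X$ by an involution, and we prove that for $n\geq 3$ it never embeds this quotient.
\end{abstract}

\maketitle

\section*{Introduction}

This article is concerned with the question of when a general polarized hyperk\"ahler manifold is embedded by its polarization. For $K3$ surfaces the answer is due to Saint-Donat~\cite{SD}: a general $K3$ surface of degree $2d$ is embedded if $d\geq 2$, and it is a double plane if $d=1$. In dimension $2n\geq 4$ a polarization $H$ has two basic invariants, its Beauville--Bogomolov square $2d$ and its divisibility. Polarizations of divisibility $1$ exist for all $n$ and $d$ in both infinite series of known examples, the manifolds of $K3^{[n]}$ type and those of generalized Kummer type $\Kum_n$. For a general pair of $K3^{[n]}$ type and divisibility $1$, Debarre~\cite[Section 3]{Deb} showed that $H$ is very ample if $d\geq n+1$. Generic base-point-freeness in the Kummer series was studied by Varesco~\cite{Var}, and base-point-freeness and very ampleness in both series by Pilastro~\cite{Pil}. Here we answer the question completely for divisibility $1$, in both series and in every dimension. Polarizations of higher divisibility are not treated.

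\medskip

The answer (see Theorem~\ref{main} and Corollary~\ref{sharp}) is that the dimension plays no role. In the $K3^{[n]}$ series a general $H$ is very ample if and only if $d\geq 2$. For $d=1$, the power $H^m$ is very ample if and only if $m\geq 3$. This is exactly what happens on $K3$ surfaces. In the Kummer series a general $H$ is very ample for every $d\geq 1$, although on an abelian surface a polarization of degree $2d$ can be very ample only if $d\geq 5$.

\medskip

The bound $d\geq n+1$ comes from exhibiting a very ample line bundle on a Hilbert scheme of points. We start instead from a line bundle which is not ample, and whose morphism is the Hilbert--Chow contraction. In Section~\ref{embeddings} we embed the targets of these contractions. For the symmetric product of an embedded surface this is the classical Chow embedding (see~\cite[Chapter 4]{GKZ}). For singular Kummer varieties we need a statement valid for polarizations which are not very ample on the surface, and may have a single section (see Theorem~\ref{kummer}). Projective models of singular Kummer varieties of Jacobian surfaces were considered earlier in~\cite{ABGR}.

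\medskip

In Section~\ref{smoothing} we show that the contraction deforms to embeddings, whose images converge to the embedded singular variety (see Theorem~\ref{deform}), and we deduce Theorem~\ref{main}. Smoothings of the symmetric products of a double plane appear in the work of Flapan, Macr\`i, O'Grady and Sacc\`a~\cite{FMOS1}, where they serve to study involutions.

\medskip

Section~\ref{square.two} deals with the exceptional case, $K3^{[n]}$ type and square $2$. There $X$ carries an involution $\tau$, and O'Grady's L Conjecture~\cite[Conjecture 1.2]{OG05} predicts that, for general $X$, the quotient $X/\tau$ is the normalization of the image of $X$ under $|H|$. For $n=1$ and $n=2$ the quotient is in fact embedded, as $\PP^2$ and as an Eisenbud--Popescu--Walter sextic~\cite{OG06}. We prove that this pattern stops there: if $n\geq 3$, then $X/\tau$ is not embedded by $|H|$, for any $X$ (see Theorem~\ref{not.embedded}).

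\medskip
\noindent
{\bf Conventions.} The ground field is $\CC$. The Beauville--Bogomolov form of a hyperk\"ahler manifold $X$ is denoted by $q$. The divisibility of a line bundle $H$ is the positive generator of $q(c_1(H),H^2(X,\ZZ))$. A polarization is an ample line bundle with primitive first Chern class. Fix $n\geq 2$, $d\geq 1$ and one of the types $K3^{[n]}$, $\Kum_n$. The moduli space of polarized manifolds of that type with $q(H)=2d$ and divisibility $1$ is irreducible (see~\cite{Apo} and~\cite[Section 3]{Deb} for $K3^{[n]}$ type, and~\cite{Ono} for $\Kum_n$ type). The word \emph{general} refers to a dense Zariski open subset of this space.

\section{Symmetric products and singular Kummer varieties. Embeddings}\label{embeddings}

In this section we prove that certain natural line bundles on symmetric products and on singular Kummer varieties are very ample. Since these varieties are singular, the main point is to control their Zariski tangent spaces. We first fix notation.

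\begin{definition}\label{sym}
Let $S$ be a smooth projective surface and let $L$ be a line bundle on $S$. We denote by $S^{(r)}=S^r/\mathfrak S_r$ the $r$-th symmetric product. The bundle $L^{\boxtimes r}$, with the permutation action, descends to a line bundle $L^{(r)}$ on $S^{(r)}$. For $s\in H^0(L)$, the section $s^{\boxtimes r}$ descends to a section $s^{(r)}$ of $L^{(r)}$.
\end{definition}

\noindent
One has $H^0(L^{(r)})=\Sym^rH^0(L)$ and $(L^m)^{(r)}=(L^{(r)})^m$, and $L^{(r)}$ is ample if $L$ is.

Let $z=\sum_j r_jx_j$ be a point of $S^{(r)}$, where the $x_j$ are distinct and $r_j>0$. Let $\SO_z$ and $\SO_{x_j}$ be the analytic local rings of $S^{(r)}$ and $S$ at these points. An element $f\in\bigoplus_j\SO_{x_j}$ is a germ of a function along the support of $z$, and it defines two elements of $\SO_z$:
\begin{equation*}
\Tr f\,(y_1+\dots+y_r)=\sum_i f(y_i),\qquad \Nm f\,(y_1+\dots+y_r)=\prod_i f(y_i).
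\end{equation*}

\begin{lemma}\label{tangent}
Let $v:\SO_z\to\CC$ be a Zariski tangent vector to $S^{(r)}$ at $z$, and set $D_v(f)=v(\Tr f)$.
\begin{enumerate}
\item In local coordinates at the points $x_j$ one has $D_v(f)=\sum_j(P_j(\partial)f)(x_j)$, where the $P_j$ are polynomials in two variables without constant term.
\item If $D_v=0$, then $v=0$.
\item If $f$ is a unit, then $v(\Nm f)=\Nm f(z)\cdot D_v(\log f)$, for any choice of the logarithm.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde{\SO}$ be the local ring of $S^r$ at a point over $z$, with maximal ideal $\widetilde{\fm}$. Then $\SO_z$ is the ring of invariants of $\prod_j\mathfrak S_{r_j}$ in $\widetilde{\SO}$, and $\widetilde{\SO}$ is finite over $\SO_z$. So $\widetilde{\fm}^N\subset\fm_z^2\widetilde{\SO}$ for some $N$, and averaging over the group gives $\widetilde{\fm}^N\cap\SO_z\subset\fm_z^2$. Hence $D_v$ vanishes on $\bigoplus_j\fm_{x_j}^N$. It also vanishes on locally constant germs, because their traces are constant. This proves (1).

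In characteristic $0$, the polynomials in $r_j$ vector variables which are invariant under $\mathfrak S_{r_j}$ are generated by the polarized power sums (see~\cite[Chapter II.3]{Wey}). Therefore $\fm_z/\fm_z^2$ is spanned by the elements $\Tr f$, where $f$ is a nonconstant monomial in coordinates centered at one of the $x_j$ and is zero at the others. This proves (2). Finally, (3) follows from $\Nm f=\exp(\Tr\log f)$.
\end{proof}

\noindent
The first consequence is classical. We include the proof because it is short and serves as a model for the next one.

\begin{proposition}\label{chow}
If $L$ is very ample on $S$, then $L^{(r)}$ is very ample on $S^{(r)}$ for every $r\geq 1$.
\end{proposition}

\begin{proof}
For $z=y_1+\dots+y_r$, the function $s\mapsto s^{(r)}(z)$ on $H^0(L)$ is, up to a scalar, the product of the $r$ linear forms of evaluation at the $y_i$. It is nonzero and, by unique factorization, it determines $z$. So $|L^{(r)}|$ defines an injective morphism.

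Let $v$ be a tangent vector at $z$ which is killed by the differential of this morphism. Choose $s_0\in H^0(L)$ with no zero on the support of $z$. For $s\in H^0(L)$ and $f=s/s_0$ we have
\begin{equation*}
(s_0+\epsilon s)^{(r)}/s_0^{(r)}=\Nm(1+\epsilon f).
\end{equation*}
By Lemma~\ref{tangent}, (3), $D_v(\log(1+\epsilon f))=0$ for all small $\epsilon\in\CC$, so $D_v(f^k)=0$ for all $k$. These powers span the coordinate ring of the affine surface $\{s_0\neq 0\}$, which surjects onto $\bigoplus_j\SO_{x_j}/\fm_{x_j}^N$ for every $N$. Thus $D_v=0$ and $v=0$.
\end{proof}

\begin{definition}
Let $A$ be an abelian surface and let $n\geq 2$. The \emph{singular Kummer variety} $\OK_n(A)\subset A^{(n+1)}$ is the fiber over $0$ of the sum map $A^{(n+1)}\to A$.
\end{definition}

\noindent
It is the quotient by $\mathfrak S_{n+1}$ of the abelian variety $\{\sum y_i=0\}\subset A^{n+1}$, so it is normal. All the translates of a line bundle on $A$ induce the same line bundle on $\OK_n(A)$. This provides many more sections than those used in Proposition~\ref{chow}.

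\begin{theorem}\label{kummer}
Let $A$ be an abelian surface whose N\'eron--Severi group is generated by the class of an ample line bundle $L$. Then, for every $n\geq 2$, the restriction $\OH$ of $L^{(n+1)}$ to $\OK_n(A)$ is very ample.
\end{theorem}

\begin{proof}
Step 1. We choose a curve. Every member of $|L|$ is integral, because $L$ generates the N\'eron--Severi group. A translation which preserves a member of $|L|$ lies in the finite group $K(L)=\{a : t_a^*L\simeq L\}$. This group acts faithfully on $|L|$, because the commutator pairing of the theta group is nondegenerate (see~\cite[Chapter 6]{BL}). So there is an integral curve $\Theta\in|L|$ which is preserved by no nonzero translation. In particular:
\begin{enumerate}
\item[(a)] the curves $\Theta-x$, for $x\in A$, are pairwise distinct;
\item[(b)] the Gauss map of $\Theta$ is not constant, since otherwise the flow of a nonzero constant vector field would preserve $\Theta$.
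\end{enumerate}

\medskip
\noindent
Step 2. We construct sections of $\OH$. Write $A=\CC^2/\Lambda$, and let $\theta$ be a canonical theta function for $L$ with divisor $\Theta$. Thus
\begin{equation}\label{automorphy}
\theta(y+\lambda)=\chi(\lambda)\exp\left(\pi\langle y,\lambda\rangle+\tfrac{\pi}{2}\langle\lambda,\lambda\rangle\right)\theta(y)\qquad(\lambda\in\Lambda),
\end{equation}
where $\langle\ ,\ \rangle$ is the Hermitian form of $L$ and $\chi$ is its semicharacter. For $a\in\CC^2$ consider the function
\begin{equation*}
\sigma_a(y_0,\dots,y_n)=\prod_{i=0}^n\theta(y_i+a)
\end{equation*}
on the subspace $\{\sum y_i=0\}$ of $(\CC^2)^{n+1}$. If $\lambda_i\in\Lambda$ and $\sum\lambda_i=0$, then $\sum\langle a,\lambda_i\rangle=0$. So, by~\eqref{automorphy}, the factor of automorphy of $\sigma_a$ is the same as that of $\sigma_0$. Since $\sigma_a$ is symmetric, it is a section of $\OH$.

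Let $z\in\OK_n(A)$ be represented by $(y_0,\dots,y_n)$. The function $a\mapsto\sigma_a(y_0,\dots,y_n)$ is not identically zero, and its divisor is the pullback of $\sum_i(\Theta-y_i)$. By (a), this divisor determines $z$. Hence $|\OH|$ defines an injective morphism.

\medskip
\noindent
Step 3. We show that the differential of this morphism is injective. Let $z=\sum_jr_jx_j$, with the $x_j$ distinct, and let $v$ be a tangent vector to $\OK_n(A)$ at $z$ which is killed by the differential. We regard $v$ also as a tangent vector to $A^{(n+1)}$. Choose lifts $\tilde x_j\in\CC^2$, and use them to identify neighborhoods of the $x_j$ with open subsets of $\CC^2$.

Let $a,b\in\CC^2$ be such that $\sigma_a$ and $\sigma_b$ do not vanish at $z$. Then $f(y)=\theta(y+a)/\theta(y+b)$ is a unit along the support of $z$. By~\eqref{automorphy}, translating $y$ by an element of $\Lambda$ multiplies $f$ by a nonzero constant. So, on $\OK_n(A)$ near $z$, the function $\Nm f$ is a nonzero constant multiple of $\sigma_a/\sigma_b$, and $v(\Nm f)=0$. By Lemma~\ref{tangent} this means that $\Phi(a)=\Phi(b)$, where
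\begin{equation*}
\Phi(a)=\sum_j\big(P_j(\partial)\log\theta\big)(\tilde x_j+a).
\end{equation*}
The $P_j$ have no constant term, so $\Phi$ is a meromorphic function on $\CC^2$. We have shown that it is constant.

Suppose that some $P_j$ is nonzero. Let $e\geq 1$ be its degree and let $p$ be its homogeneous part of degree $e$. Then
\begin{equation*}
P_j(\partial)\log\theta=(-1)^{e-1}(e-1)!\,\frac{p(\partial_1\theta,\partial_2\theta)}{\theta^e}+\frac{g}{\theta^{e-1}}
\end{equation*}
with $g$ holomorphic. The binary form $p$ has finitely many zeros on $\PP^1$, so, by (b), $p(\partial_1\theta,\partial_2\theta)$ does not vanish at a general point of $\Theta$. Therefore the $j$-th summand of $\Phi$ has a pole along the pullback of $\Theta-x_j$. By (a), the other summands are holomorphic at a general point of this curve. This contradicts the constancy of $\Phi$. Hence $D_v=0$, and $v=0$ by Lemma~\ref{tangent}, (2).
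\end{proof}

\section{Deformation of contractions and smoothing of symmetric products}\label{smoothing}

In this section we pass from the singular varieties of Section~\ref{embeddings} to smooth ones. Theorem~\ref{deform} shows that a birational contraction of a hyperk\"ahler manifold, followed by an embedding, deforms to embeddings. Theorem~\ref{main} is obtained by applying this to the Hilbert--Chow morphism. We recall first the deformations that will be used.

\begin{remark}\label{def.space}
Let $X_0$ be a projective hyperk\"ahler manifold and let $H_0$ be a nef and big line bundle on $X_0$. The pair has a universal deformation $(\pi:\SX\to B,\SH)$ over a smooth germ $(B,0)$ of dimension $b_2(X_0)-3$, whose fibers $(X_t,H_t)$ are hyperk\"ahler (see~\cite[Section 1]{Huy}).
\begin{enumerate}
\item For $k\geq 1$, Kawamata--Viehweg vanishing gives $H^i(H_0^k)=0$ for $i>0$. So, for each fixed $k$ and after shrinking $B$, the sheaf $\pi_*\SH^k$ is free, with fiber $H^0(H_t^k)$ at $t$.
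\item There are points $t$ arbitrarily close to $0$ such that $H_t$ is ample. Indeed, by the local Torelli theorem, $X_t$ has Picard number $1$ for very general $t$. Since $q(H_t)>0$, the manifold $X_t$ is projective by~\cite[Theorem 3.11 and Erratum]{Huy}. So one of $H_t$, $H_t^{-1}$ is ample. By (1) a positive power of $H_t$ has sections, so it is $H_t$ that is ample.
\end{enumerate}
\end{remark}

\begin{theorem}\label{deform}
Let $\rho:X_0\to\OX$ be a birational morphism from a projective hyperk\"ahler manifold onto a normal projective variety. Let $\OH$ be an ample line bundle on $\OX$ and let $m\geq 1$ be such that $\OH^m$ is very ample. Let $(\SX\to B,\SH)$ be the universal deformation of $(X_0,\rho^*\OH)$. Then, after shrinking $B$:
\begin{enumerate}
\item for every $t\in B$ such that $H_t$ is ample, $H_t^m$ is very ample;
\item if $\pi_*\SH^m$ is trivialized and $t$ tends to $0$ through such points, then the Hilbert points of the images of $X_t$ under $|H_t^m|$ converge to the Hilbert point of the image of $\OX$ under $|\OH^m|$.
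\end{enumerate}
\end{theorem}

\begin{proof}
Since $\OX$ is normal, $\rho_*\SO_{X_0}=\SO_{\OX}$. So $H^0(H_0^k)=H^0(\OH^k)$ for all $k$, where $H_0=\rho^*\OH$. The polynomial $\chi(H_t^k)$ does not depend on $t$. By Matsusaka's big theorem~\cite{Mat} there is therefore an integer $k_0$ such that $H_t^k$ is very ample whenever $k\geq k_0$ and $H_t$ is ample. Since $\OH^m$ is very ample, we can fix $k\geq k_0$ such that
\begin{equation*}
\mu_0:\Sym^kH^0(\OH^m)\longrightarrow H^0(\OH^{mk})
\end{equation*}
is surjective and its kernel cuts out $\OX$ as a scheme.

By Remark~\ref{def.space}, (1), after shrinking $B$, the map $\mu_0$ is the fiber at $0$ of a map of free sheaves
\begin{equation*}
\mu:\Sym^k\pi_*\SH^m\longrightarrow\pi_*\SH^{mk},
\end{equation*}
whose fiber $\mu_t$ at $t$ is the multiplication map of $(X_t,H_t^m)$. Shrinking $B$ again, we may assume that $\mu$ is surjective. Let $H_t$ be ample. Then $H_t^{mk}$ is very ample, and all its sections are polynomials in the sections of $H_t^m$. So $|H_t^m|$ has no base points, and its morphism followed by the $k$-th Veronese map is a closed immersion. Hence $H_t^m$ is very ample. This proves (1).

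For (2) we identify the limit by its Hilbert polynomial, as is done for $K3$ carpets in~\cite[Section 3]{GGP}. The Hilbert scheme is compact, so it suffices to show that any limit $Z$ of a sequence of the embedded $X_t$, with $t\to 0$, equals $\OX$. The kernel of $\mu$ is a subbundle and $\ker\mu_t$ vanishes on $X_t$. So $\ker\mu_0$ vanishes on $Z$, that is, $Z\subset\OX$. The Hilbert polynomial of $Z$ takes at $l\geq 1$ the value $\chi(H_0^{ml})=h^0(\OH^{ml})$, so it is the Hilbert polynomial of $\OX$. Therefore $Z=\OX$.
\end{proof}

\noindent
We can now prove the main result.

\begin{theorem}\label{main}
Let $n\geq 2$ and $d\geq 1$, and let $(X,H)$ be a general polarized hyperk\"ahler manifold of $K3^{[n]}$ type or of $\Kum_n$ type, with $H$ of square $2d$ and divisibility $1$.
\begin{enumerate}
\item If $X$ is of $K3^{[n]}$ type and $d\geq 2$, then $H$ is very ample.
\item If $X$ is of $K3^{[n]}$ type and $d=1$, then $H^m$ is very ample for all $m\geq 3$.
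\item If $X$ is of $\Kum_n$ type, then $H$ is very ample.
\end{enumerate}
\end{theorem}

\begin{proof}
By Kodaira vanishing, $h^0(H^m)$ is constant in families of polarized hyperk\"ahler manifolds, so the very ampleness of $H^m$ is a Zariski open condition. The moduli space is irreducible. So, for each given $m$, it is enough to find one pair for which $H^m$ is very ample. In (2) only $m=3,4,5$ need to be considered, since every $m\geq 3$ is a sum of these numbers.

For (1) and (2), let $S$ be a $K3$ surface whose Picard group is generated by an ample line bundle $L$ with $L^2=2d$. By~\cite{SD}, $L$ is very ample if $d\geq 2$, and $L^m$ is very ample for $m\geq 3$ if $d=1$. Let
\begin{equation*}
\rho:X_0=S^{[n]}\longrightarrow\OX=S^{(n)}
\end{equation*}
be the Hilbert--Chow morphism and let $\OH=L^{(n)}$. By Proposition~\ref{chow}, $\OH$ is very ample if $d\geq 2$, and $\OH^m$ is very ample for $m\geq 3$ if $d=1$.

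For (3), let $(S,L)$ be a very general abelian surface with a polarization of type $(1,d)$. Then $L^2=2d$ and $L$ generates the N\'eron--Severi group. Let $\rho:X_0\to\OX=\OK_n(S)$ be the Hilbert--Chow morphism of the generalized Kummer variety, and let $\OH$ be the restriction of $L^{(n+1)}$. By Theorem~\ref{kummer}, $\OH$ is very ample.

In all cases there is an orthogonal decomposition
\begin{equation*}
H^2(X_0,\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta,
\end{equation*}
in which $q$ restricts to the intersection form of $S$ and $c_1(\rho^*\OH)=c_1(L)$ (see~\cite{Bea83} and~\cite[Section 3]{Deb}). The class $c_1(L)$ is primitive in the unimodular lattice $H^2(S,\ZZ)$. So $\rho^*\OH$ is primitive, of square $2d$ and of divisibility $1$, and the same holds for its deformations $H_t$. By Remark~\ref{def.space}, (2), and Theorem~\ref{deform}, one of the pairs $(X_t,H_t)$ is the example we need.
\end{proof}

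\begin{remark}
The smallest case of (3) allows a numerical check. For $n=2$ and $d=1$ one has $h^0(H)=9$, so the theorem yields a smooth fourfold in $\PP^8$. Its normal bundle must then satisfy $c_4(N)=(H^4)^2$. For this polarization $H^4=36$, $c_2H^2=108$, $c_2^2=756$ and $c_4=108$, where $c_i=c_i(X)$. Indeed,
\begin{equation*}
c_4(N)=126\,H^4-36\,c_2H^2+c_2^2-c_4=1296=36^2.
\end{equation*}
\end{remark}

\section{Polarizations of square two}\label{square.two}

Throughout this section $(X,H)$ is an arbitrary polarized manifold of $K3^{[n]}$ type, $n\geq 2$, with $H$ of square $2$ and divisibility $1$. We show that Theorem~\ref{main} cannot be improved in this case (see Corollary~\ref{sharp}) and that, for $n\geq 3$, $|H|$ does not even embed the quotient of $X$ by its involution (see Theorem~\ref{not.embedded}). We need the following facts from~\cite{FMOS1}.

\begin{remark}\label{involution}
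\
\begin{enumerate}
\item There is a unique involution $\tau$ of $X$ whose invariant lattice in $H^2(X,\ZZ)$ is $\ZZ c_1(H)$. It is antisymplectic, and for fixed $n$ all the triples $(X,H,\tau)$ are deformation equivalent (see~\cite[Sections 1.2 and 1.3]{FMOS1}).
\item The fixed locus $F$ of $\tau$ is a connected Lagrangian submanifold (see~\cite[Main Theorem]{FMOS1}). In particular $\dim F=n$ and $N_{F/X}^*\simeq T_F$.
\item Let $S\to\PP^2$ be the double cover branched along a smooth sextic, let $\iota$ be its involution and let $L$ be the pullback of $\SO_{\PP^2}(1)$. There is a flat proper family $\SY$ over a smooth germ, with a line bundle $\SL$ and a fiberwise involution, whose central fiber is $(S^{(n)},L^{(n)},\iota^{(n)})$ and whose general fiber is a triple as in (1) (see~\cite[Proposition 2.1, Corollary 2.2 and Example 2.4]{FMOS1}).
\end{enumerate}
\end{remark}

\noindent
We lift $\tau$ to $H^2\simeq H\otimes\tau^*H$ by exchanging the factors. This lift acts trivially on the fibers over $F$. For even $m\geq 2$, let $T(m)$ be the trace of the induced involution of $H^0(H^m)$. Let $h$ be the restriction of $c_1(H)$ to $F$, and let $\xi_1,\dots,\xi_n$ be the Chern roots of $T_F$. We compute $T(m)$ in two ways. The first one uses the holomorphic Lefschetz formula, as Beauville did in~\cite{Bea11} for the trivial bundle.

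\begin{proposition}\label{trace}
Let $m\geq 2$ be even, and set $a=\binom{m+2}{2}$ and $b=\binom{m-1}{2}$. Then
\begin{equation}\label{lefschetz}
T(m)=\int_Fe^{mh}\prod_{i=1}^n\frac{\xi_i}{e^{\xi_i}-e^{-\xi_i}},
\end{equation}
and $T(m)$ is also the coefficient of $t^n$ in $(1-t)^{-a}(1+t)^{-b}$.
\end{proposition}

\begin{proof}
The higher cohomology of $H^m$ vanishes, and $\tau$ acts by $-1$ on $N_{F/X}^*\simeq T_F$. So the holomorphic Lefschetz formula~\cite[Section 4]{AS} gives
\begin{equation*}
T(m)=\int_Fe^{mh}\prod_{i=1}^n\frac{\xi_i}{(1-e^{-\xi_i})(1+e^{\xi_i})},
\end{equation*}
which is~\eqref{lefschetz}. By Remark~\ref{involution}, (1), this number is the same for all $(X,H)$. We may thus compute it on a general fiber of the family $\SY$ of Remark~\ref{involution}, (3).

Denote the involution of $\SY$ also by $\tau$, and lift it to $(\SL\otimes\tau^*\SL)^{m/2}$ by exchanging the factors. On the central fiber this bundle is $(L^m)^{(n)}$. The lift agrees there with the one induced by the natural action of $\iota$ on the pullback of $\SO_{\PP^2}(m)$, since both act trivially on the fibers over the fixed points. By the K\"unneth formula, $(L^m)^{(n)}$ has no higher cohomology. So the direct image of $(\SL\otimes\tau^*\SL)^{m/2}$ is locally free and commutes with base change, and the ranks of its two eigensheaves are constant. Hence $T(m)$ is the trace of $\iota$ on $\Sym^nH^0(L^m)$. Finally,
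\begin{equation*}
H^0(L^m)=H^0(\SO_{\PP^2}(m))\oplus H^0(\SO_{\PP^2}(m-3)),
\end{equation*}
where the summands have dimensions $a$ and $b$, and $\iota$ acts on them by $1$ and $-1$.
\end{proof}

\noindent
The same family shows that $h^0(H^m)=\dim\Sym^nH^0(L^m)$ for all $m\geq 1$. In particular,
\begin{equation}\label{sections}
h^0(H)=\binom{n+2}{2},\qquad h^0(H^2)=\binom{n+5}{5}.
\end{equation}
We obtain the sharpness of Theorem~\ref{main}. The assertion on $H^0(H)$ in the next statement is also proved in~\cite{FMOS2}.

\begin{corollary}\label{sharp}
The involution $\tau$ acts trivially on $H^0(H^2)$, and it has a lift to $H$ which acts trivially on $H^0(H)$. In particular, neither $H$ nor $H^2$ is very ample.
\end{corollary}

\begin{proof}
For $m=2$ we have $a=6$ and $b=0$, so $T(2)=h^0(H^2)$. Now take a lift of $\tau$ to $H$ of order two. If it had both eigenvalues $1$ and $-1$ on $H^0(H)$, the product of two corresponding eigenvectors would be a nonzero anti-invariant section of $H^2$. So either this lift or its negative acts trivially on $H^0(H)$.
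\end{proof}

\noindent
Next we extract two characteristic numbers of $F$ from Proposition~\ref{trace}. Define positive rational numbers $\alpha_k$ by $\sum_{k\geq 0}\alpha_ku^k=\exp(3u+u^2/2)$, and set $\alpha_k=0$ for $k<0$. Thus $\alpha_0=1$, $\alpha_1=3$, $\alpha_2=5$ and $\alpha_3=6$.

\begin{lemma}\label{numbers}
One has
\begin{align*}
\int_Fh^n&=2^n\,n!\,\alpha_n,\\
\int_F\ch_2(T_F)\,h^{n-2}&=-3\cdot 2^n\,(n-2)!\left(\alpha_{n-2}+\alpha_{n-3}+\tfrac14\alpha_{n-4}\right).
\end{align*}
In particular the second number is negative.
\end{lemma}

\begin{proof}
We have $\xi/(e^\xi-e^{-\xi})=\frac12(1-\xi^2/6+O(\xi^4))$ and $\sum\xi_i^2=2\ch_2(T_F)$. So~\eqref{lefschetz} gives
\begin{equation*}
2^nT(m)=\frac{m^n}{n!}\int_Fh^n-\frac{m^{n-2}}{3\,(n-2)!}\int_F\ch_2(T_F)\,h^{n-2}+O(m^{n-4}).
\end{equation*}
On the other hand, $a-b=3m$ and $a+b=m^2+2$, so
\begin{equation*}
(1-t)^{-a}(1+t)^{-b}=\exp\Big(3m\sum_{j\ \mathrm{odd}}\frac{t^j}{j}+(m^2+2)\sum_{j\ \mathrm{even}}\frac{t^j}{j}\Big),
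\end{equation*}
where $j$ runs over positive integers. For $t=u/m$ this series becomes
\begin{equation*}
\exp\Big(3u+\frac{u^2}{2}\Big)\Big(1+\frac{1}{m^2}\Big(u^2+u^3+\frac{u^4}{4}\Big)+O(m^{-4})\Big),
\end{equation*}
and by Proposition~\ref{trace} its coefficient of $u^n$ is $T(m)/m^n$. Comparing the two expansions of $T(m)$ yields the result.
\end{proof}

\noindent
By Corollary~\ref{sharp}, $|H|$ defines a rational map $\nu:X/\tau\dashrightarrow\PP(H^0(H)^*)$. The behavior of $|H|$ near $F$ is considered in~\cite[Section 6]{FMOS2}, in connection with the canonical bundle of $F$. It is along $F$ that we find an obstruction to $\nu$ being an embedding.

\begin{theorem}\label{not.embedded}
Let $n\geq 3$. There is a nonempty closed subset $Z\subset F$, of dimension at least $n-1$, such that every point of $Z$ is either a base point of $|H|$ or a point at which the differential of $\nu$ is not injective. In particular, $|H|$ does not embed $X/\tau$.
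\end{theorem}

\begin{proof}
Use the lift of $\tau$ to $H$ given by Corollary~\ref{sharp}. If it acts by $-1$ on the fibers over $F$, then $F$ lies in the base locus and we take $Z=F$. So assume that it acts trivially on them. Then $H$ descends to a line bundle $H'$ on $Q=X/\tau$, and $H^0(H')=H^0(H)$.

Near a point of $F$, the pair $(Q,F)$ is analytically isomorphic to $(\CC^n\times(\CC^n/\pm1),\,\CC^n\times\{0\})$. Hence $\Omega_Q|_F$ is locally free, and it fits in an exact sequence
\begin{equation}\label{cotangent}
0\longrightarrow\Sym^2N_{F/X}^*\longrightarrow\Omega_Q|_F\longrightarrow\Omega_F\longrightarrow 0.
\end{equation}
Let $\SP$ be the restriction to $F$ of the sheaf of first order principal parts of $H'$. It is an extension
\begin{equation}\label{parts}
0\longrightarrow\Omega_Q|_F\otimes H\longrightarrow\SP\longrightarrow H|_F\longrightarrow 0,
\end{equation}
so it is a vector bundle of rank
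\begin{equation*}
r=1+n+\binom{n+1}{2}=\binom{n+2}{2}.
\end{equation*}
By~\eqref{sections}, the jet map $H^0(H')\otimes\SO_F\to\SP$ is a map between bundles of the same rank. It is surjective at $x\in F$ if and only if $x$ is not a base point and the differential of $\nu$ is injective at $x$. Let $Z$ be the zero locus of its determinant. It only remains to show that $Z$ is not empty.

If $Z$ is empty, then $\SP$ is trivial. From~\eqref{cotangent}, \eqref{parts} and $N_{F/X}^*\simeq T_F$ we get, in $H^*(F,\QQ)$,
\begin{equation}\label{character}
1+\ch(\Omega_F)+\ch(\Sym^2T_F)=r\,e^{-h}.
\end{equation}
Set $c=c_1(T_F)$. Then $c_1(\Sym^2T_F)=(n+1)c$ and $\ch_2(\Sym^2T_F)=(n+2)\ch_2(T_F)+c^2/2$. So the parts of degree $1$ and $2$ of~\eqref{character} are
\begin{equation*}
nc=-rh,\qquad (n+3)\ch_2(T_F)+\frac{c^2}{2}=\frac{r\,h^2}{2}.
\end{equation*}
Eliminating $c$, we obtain
\begin{equation}\label{ratio}
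\ch_2(T_F)=\frac{r\,(n^2-r)}{2n^2(n+3)}\,h^2.
\end{equation}
If $n\geq 4$, then $n^2-r=(n^2-3n-2)/2$ is positive. So $\int_F\ch_2(T_F)h^{n-2}>0$, which contradicts Lemma~\ref{numbers}. If $n=3$, then $r=10$ and the coefficient in~\eqref{ratio} is $-5/54$. But Lemma~\ref{numbers} gives $\int_F\ch_2(T_F)h=-96$ and $\int_Fh^3=288$, whose quotient is $-1/3$. This is again a contradiction.
\end{proof}

\begin{remark}
For $n=2$ there is no contradiction, as must be the case by~\cite{OG06}. The coefficient in~\eqref{ratio} is then $-3/10$, and Lemma~\ref{numbers} gives $\int_F\ch_2(T_F)=-12$ and $\int_Fh^2=40$.
\end{remark}

\noindent
In the situation predicted by the L Conjecture, Theorem~\ref{not.embedded} has the following consequence.

\begin{corollary}
Let $n\geq 3$, and suppose that $|H|$ defines a morphism of degree $2$ onto its image $Y$. Then $Y$ is not normal, and its non-normal locus has dimension at least $n-1$.
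\end{corollary}

\begin{proof}
Since $H$ is ample, $\nu:X/\tau\to Y$ is finite. It is birational by hypothesis, so it is the normalization of $Y$. Hence it is an isomorphism over the normal locus of $Y$. By Theorem~\ref{not.embedded}, this locus does not meet $\nu(Z)$, which has dimension at least $n-1$.
\end{proof}

\end{document}
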